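\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Eg}{\mathsf E}
\newcommand{\Pg}{\mathsf P}
\newcommand{\Cg}{\mathsf C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mph}{m_{\rm phys}}

\title{Analyticity of the sinh-Gordon model in the coupling constant}
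\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact formulas are conjectured for the mass, the free energy and the one-point functions of the massless sinh-Gordon model on $\R^2$, and their validity beyond $b^2=1/2$ is disputed. We prove that the mass, the free energy and the correlation functions of the infinite-volume Euclidean model are real analytic in $b$ on the entire subcritical range $b^2\in(0,1)$. Thus there is no transition at $b^2=1/2$, and any of the conjectured formulas that holds on some interval of couplings holds up to the self-dual point. This answers, for the Euclidean model, a question of Abdelghani, Bauerschmidt, Hofstetter and Zeitouni.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The sinh-Gordon model is believed to be exactly solvable, but there is no agreement on the range of couplings in which the proposed solution describes the path integral. This paper shows that this range cannot end before the self-dual point.

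The model is the formal measure
\begin{equation}\label{e:formal}
 \exp\Big[-\frac1{4\pi}\int_{\R^2}|\nabla\varphi|^2\,dx-\frac{\mu}{4b^2}\int_{\R^2}{:}\cosh(2b\varphi){:}\,dx\Big]\,d\varphi .
\end{equation}
Its interaction is a sum of two Gaussian multiplicative chaos (GMC) measures. These exist for $b^2<1$ and have a second moment for $b^2<1/2$. Closed expressions for the mass, the free energy and the one-point functions were proposed in \cite{Zam,LZ,FLZZ}, largely by substituting $\beta=ib$ in predictions for the sine-Gordon model. The sine-Gordon particle used in this substitution disappears at $\beta^2=1/2$, and the second order of perturbation theory in $\mu$ for \eqref{e:formal} diverges at $b^2=1/2$. It has therefore been asked whether the formulas, which are not doubted at weak coupling, fail at some threshold below $b=1$; see \cite[Section~2.2.7]{KLM} and \cite[Section~3.2.2]{Til}.

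On the rigorous side, the model was constructed on a cylinder in \cite{GGV}, and its free energy was bounded in \cite{BOW}. The form factor bootstrap is studied in \cite{Koz}. Abdelghani, Bauerschmidt, Hofstetter and Zeitouni \cite{ABHZ} obtained the infinite-volume limit and a mass gap for the hierarchical model with $b^2<1$. Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} then obtained both for the Euclidean model with $b^2<1/2$. These results concern one value of $b$ at a time. To address the controversy, \cite[Questions~1 and~2]{ABHZ} asks whether the infinite-volume correlation functions are analytic in $b^2\in(0,1/2)$, and whether they are analytic in $b^2\in(0,1)$. We show that they are, directly for the Euclidean model, and that the same is true of the mass.

The GMC itself is analytic in its parameter, see \cite{Jego} and the references there. This does not give analyticity of \eqref{e:formal}, even in finite volume, because the real part of a complex GMC is not bounded below and has heavy tails. Moreover, an imaginary shift of $\varphi$ that corrects the phase of one of the two exponentials doubles the phase of the other.

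\subsection{Euclidean sinh-Gordon model}

Throughout,
\[
 \gamma=2b,\qquad Q=b+1/b,\qquad q=\gamma Q=2+2b^2,\qquad \lambda=\mu/(8b^2).
\]
Let $\T=\R^2/R\Z^2$ with $R\ge100$ an integer. Let $\Pg$ be the $\sigma$-finite law of $\varphi=c+X$, where $c$ is distributed according to Lebesgue measure and $X$ is the mean-zero free field with covariance $G=2\pi(-\Delta)^{-1}$. With $\varphi_\epsilon$ the circle average, set
\begin{equation}
 M^\pm(dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\pm\gamma\varphi_\epsilon(x)}dx,\qquad
 V=\lambda(M^++M^-),\qquad \nu_R=Z_R^{-1}e^{-V(\T)}\,\Pg .
\end{equation}
The normalization $Z_R$ is finite \cite{BOW}.

Fix distinct points $x_1,\dots,x_l$ and numbers $\sigma_1,\dots,\sigma_l\in(-1,1)$, where $l=0$ is allowed. For bounded compactly supported functions $J=(J_0,J_+,J_-)$ we consider the observable
\begin{equation}\label{e:O}
 O=e^{\varphi(J_0)+M^+(J_+)+M^-(J_-)}\prod_{k=1}^l\mathcal V_{\sigma_kQ}(x_k),\qquad
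 \mathcal V_\alpha=\lim_{\epsilon\to0}\epsilon^{\alpha^2/2}e^{\alpha\varphi_\epsilon}.
\end{equation}
As usual, its expectation $\avg O_R$ is defined by Girsanov's formula, see \eqref{e:girsanov}. The weights $\sigma_kQ$ cover the whole Seiberg range $(-Q,Q)$.

\begin{theorem}\label{thm:main}
Let $\mu>0$.

\smallskip\noindent
(i) For every $b\in(0,1)$, the measures $\nu_R$ converge as $R\to\infty$, in total variation on every bounded set, to a probability measure with expectation $\avg\cdot$. With $B_{n,k}=(n,k)+[0,1)^2$, the free energy and the mass
\begin{equation}\label{e:fm}
 f(b)=-\lim_{R\to\infty}\frac{\log Z_R}{R^2},\qquad
 \mph(b)=-\lim_{n\to\infty}\frac1n\log\sum_{k\in\Z}\avg{\varphi(1_{B_{0,0}})\varphi(1_{B_{n,k}})}
\end{equation}
exist, and $0<\mph(b)<\infty$.

\smallskip\noindent
(ii) For every $b_0\in(0,1)$ and every choice of $(x_k,\sigma_k)$ there is $r>0$ with the following property. For $J$ supported in any given bounded set, the limit $\avg O=\lim_R\avg O_R$ exists when $|b-b_0|<r$ and $\|J\|_\infty<r$, and it extends to a holomorphic function of complex $(b,J)$ in this domain. In particular, all correlation functions of the smeared fields $\varphi,M^+,M^-$ and of the $\mathcal V_{\sigma_kQ}(x_k)$ are real analytic in $b\in(0,1)$.

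\smallskip\noindent
(iii) The functions $f$ and $\mph$ are real analytic on $(0,1)$.
\end{theorem}

The main content is in (ii) and (iii). For $b^2<1/2$, a massive infinite-volume measure was first constructed in \cite{ABBD}, where an extension to $b^2<1$ is anticipated. We prove (i) by a different argument because we need estimates that are uniform in the boundary condition.

With $M_*=[-\pi\lambda\Gamma(1+b^2)/\Gamma(-b^2)]^{1/q}$, the conjectures \cite{Zam,LZ,FLZZ,KLM} read
\begin{gather}
 \mph=\frac{4\sqrt\pi\,M_*}{\Gamma(1/q)\,\Gamma(1+b^2/q)},\qquad\qquad
 f=\frac{\mph^2}{8\sin(2\pi b^2/q)},\label{e:conj1}\\
 \avg{\mathcal V_{\alpha}(0)}=M_*^{-\alpha^2/2}\exp\int_0^\infty\Big[\frac{\alpha^2}2e^{-2t}-\frac{\sinh^2(\alpha bt)}{2\sinh(b^2t)\sinh t\cosh((1+b^2)t)}\Big]\frac{dt}t.\label{e:conj2}
\end{gather}
We take $\alpha=\sigma Q$ with $\sigma\in(-1,1)$ fixed. By Theorem~\ref{thm:main}, both sides of each identity are real analytic in $b\in(0,1)$. This gives the following dichotomy.

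\begin{corollary}\label{cor}
Each of the three identities in \eqref{e:conj1}--\eqref{e:conj2} holds either for all $b\in(0,1)$ or only on a set without accumulation points in $(0,1)$. In particular, none of them can hold at weak coupling and fail somewhere in $1/2\le b^2<1$.
\end{corollary}

We do not prove the identities themselves; see Appendix~\ref{app:q}.

\subsection{Outline and interpretation}

The proof never exponentiates a complex GMC. It uses a principle that goes back to Bernstein: if holomorphic functions $f_n$ are bounded by $C^n$ in a complex neighborhood and by $e^{-cn}$ on the real axis, then $\sum_nf_n$ is analytic near the real axis (Lemma~\ref{lem:two}). All delicate estimates can thus be made at real coupling.

Two observations make this principle applicable at short distances (Section~\ref{sec:uv}). First, in terms of $\chi=\varphi/Q$, the interaction in a square of side $e^{-t}$ is about $e^{q(|\chi|-t)}$. It becomes large at $|\chi|=t$, \emph{independently of $b$}, so it can be truncated there without destroying analyticity. Second, a polynomial of degree $n$ in local averages of the truncated interaction involves only $n$ Gaussian variables at a time. Making their covariance complex costs only $C^n$. We expand the Boltzmann factor in such polynomials, indexed by forests of squares. Convergence at real coupling needs only one moment of order $p>1$, as does the convexity estimate of \cite{ABHZ}. For this reason $b^2=1/2$ plays no role.

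At long distances (Section~\ref{sec:ir}) we show that the exponential potential forgets arbitrarily large boundary values within distance one, and we deduce strong spatial mixing. In Section~\ref{sec:main} the two parts are combined: a complex change of $b$ becomes a small \emph{bounded} perturbation of the real model. Such perturbations create no zeros, as in the theory of complete analyticity of Dobrushin and Shlosman \cite{DS}. See \cite{Ott,DG} for recent results of this kind on the pressure and the correlation length of lattice models. Finally, the mass is identified with an isolated simple pole, which moves analytically with $b$.

\subsection{Notation}

The constants $c,C>0$ may depend on $b$, $\mu$ and the $(x_k,\sigma_k)$, but not on the volume, the cutoffs or the boundary conditions. A \emph{block} is a square $x+[0,1)^2$ with $x\in\Z^2$. The distance between blocks is the $\ell^\infty$ distance between their centers. For a union of blocks $X$, we write $|X|$ for the number of blocks, $X^k$ for the union of the blocks within distance $k$ of $X$, and $\cF_X$ for the $\sigma$-algebra generated by $\varphi$ in $X$.

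\section{Strong mixing at real coupling}\label{sec:ir}

We use a square lattice of mesh $\epsilon$, with $1/\epsilon$ a large integer and graph Laplacian $\Delta$. The lattice measure has density proportional to
\begin{equation}\label{e:lattice}
 \exp\Big[-\frac1{4\pi}\sum_{\{x,y\}}(\varphi_x-\varphi_y)^2-\sum_xv(\varphi_x)\Big]\prod_x1_{|\varphi_x|\le K},
\end{equation}
where the first sum is over edges, $v(s)=2\lambda_\epsilon\cosh(\gamma s)$, $\lambda_\epsilon$ is a constant multiple of $\epsilon^q$, and $K=(\log\epsilon)^2$. We write $\nu_\Lambda^\eta$ and $\E_\Lambda^\eta$ for the measure in $\Lambda$ with boundary condition $|\eta|\le K$, and $G_\Lambda=2\pi(-\Delta_\Lambda)^{-1}$ for the Dirichlet Green function. We use the following standard facts. The first two also hold without the indicator in \eqref{e:lattice}, and if $v$ is replaced by $0$ at some sites.

\begin{enumerate}
\item[(F1)] The FKG inequality holds, and $\nu_\Lambda^\eta$ increases stochastically with $\eta$. If $\eta\le\eta'$, then $\E^{\eta'}_\Lambda\varphi-\E^\eta_\Lambda\varphi$ is nonnegative and subharmonic in $\Lambda$. Indeed, the conditional mean of a spin is an increasing $1$-Lipschitz function of the average of its neighbors.

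\item[(F2)] The Brascamp--Lieb and Bakry--\'Emery inequalities \cite{BL,BGL} give
\[
 \var F\le\E(\nabla F,(G_\Lambda^{-1}+v''(\varphi))^{-1}\nabla F),\qquad
 \operatorname{Ent}e^F\le\tfrac12\E[(\nabla F,G_\Lambda\nabla F)e^F],
\]
and hence $\E e^{(g,\varphi-\E\varphi)}\le e^{(g,G_\Lambda g)/2}$.

\item[(F3)] Let $\psi$ be the Dirichlet lattice free field in a square of side $\rho\gg\epsilon$. Let $\mathfrak n=(\epsilon/\rho)^qe^{\gamma\psi}$ on the concentric square of half the size. Then $(\sum\mathfrak n_x)^{-1}$ and $\sum\mathfrak n_x\mathfrak n_y\log\frac{2\rho}{|x-y|+\epsilon}$ are tight, uniformly for $b$ in compact subsets of $(0,1)$. This follows by Kahane's convexity inequality from the usual GMC moment bounds \cite{RV}: negative moments are finite, and for some $p>1$ the mass of a subsquare of relative size $s$ has $p$-th moment $O(s^{2+c})$.

\item[(F4)] For the free field on $\T$ with its average restricted to a bounded interval, and a suitable constant in $\lambda_\epsilon$, the field and the measure $\sum_xv(\varphi_x)\delta_x$ converge jointly in law to $(\varphi,V)$ \cite{RV,Sha}. The indicator in \eqref{e:lattice} tends to $1$ in probability.
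\end{enumerate}

Lemma~\ref{lem:KO} below and (F2) show that the average of $\varphi$ is tight under \eqref{e:lattice}. Hence \eqref{e:lattice} converges to $\nu_R$, jointly with its interaction. This section proves three propositions.

\begin{proposition}\label{prop:mix}
Let $\Lambda$ be a union of blocks, and let $\eta,\eta'$ differ only on one block $B\not\subset\Lambda$. Then the marginals of $\nu_\Lambda^\eta$ and $\nu_\Lambda^{\eta'}$ on the blocks at distance at least $n$ from $B$ differ by at most $Ce^{-cn}$ in total variation.
\end{proposition}

Here and in Lemmas~\ref{lem:KO} and~\ref{lem:contr} the constants are locally uniform in $b$, and the torus may be rectangular.

An \emph{interaction} is a sum $H=\sum_YH_Y$ over nonempty unions of blocks, where $H_Y$ is complex and $\cF_Y$-measurable. Its norm is $\|H\|=\sup_B\sum_{Y\supset B}e^{|Y|}\|H_Y\|_\infty$.

\begin{proposition}\label{prop:zero}
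There is $\varepsilon_0>0$ such that, if $\|H\|,\|H'\|\le\varepsilon_0$ and $g$ is $\cF_Y$-measurable, then $\nu_R[e^H]\neq0$ and
\begin{equation}\label{e:zero}
 \Big|\frac{\nu_R[ge^H]}{\nu_R[e^H]}\Big|\le e^{|Y|}\|g\|_\infty,\qquad
 \Big|\frac{\nu_R[e^{H'}]}{\nu_R[e^H]}\Big|\le\exp\sum_{Y'}e^{|Y'|}\|H_{Y'}-H'_{Y'}\|_\infty .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:hole}
Let $Y\ne\T$ be a union of blocks, and let $g$ be smooth, of mean zero and supported in $Y$. Then almost surely
\[
 \nu_R\big[e^{V(Y)+\varphi(g)}\,\big|\,\cF_{\T\setminus Y^3}\big]\le\exp\big(C|Y|+C\|g\|_{L^1}+\tfrac12(g,Gg)\big).
\]
\end{proposition}

\subsection{Estimates uniform in the boundary condition}

The first lemma is a probabilistic version of the Keller--Osserman bound for the equation $\Delta u=\sinh u$.

\begin{lemma}\label{lem:KO}
If $D$ is a square of side at most $2$, then $|\E_D^\eta\varphi_x|\le C\dist(x,D^c)^{-1/2}$. Consequently $\epsilon^2\sum_{x\in B}|\E_\Lambda^\eta\varphi_x|\le C$ for every block $B\subset\Lambda$.
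\end{lemma}

\begin{proof}
By symmetry and (F1), it suffices to prove an upper bound when $\eta\equiv K$. We may also drop the indicator in \eqref{e:lattice}. Indeed, without it $u=\E\varphi$ satisfies $0\le u\le K$, so the constraint $\varphi\ge-K$ fails with probability $O(\epsilon^{10})$ by (F2). The further constraint $\varphi\le K$ only lowers the mean. Without the indicator, integration by parts gives $\Delta u=2\pi\E v'(\varphi)$, and this is nonnegative by (F1).

We claim that if $y=u(x)$ is larger than a constant, and the square $S$ of side $y^{-2}$ centered at $x$ lies in $D$, then $\max_Su>2y$. The lemma follows, since $u$ is bounded and the claim could be iterated indefinitely if $\dist(x,D^c)>Cy^{-2}$. As $y\le K$, all squares below are much larger than $\epsilon$.

Suppose that $u\le2y$ on $S$, and let $S'$ be the concentric square of half the size. Testing $\Delta u$ against a cutoff function gives
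\begin{equation}\label{e:riesz}
 \sum_{S'}\Delta u\le Cy .
\end{equation}
Tile $S'$ by squares $A$ of side $\rho\approx y^{-4}$. In such a square let $h$ be the harmonic extension of $\varphi|_{\partial A}$, and $\bar h=\E h$. Then $0\le u\le\bar h\le2y$. The average of $u$ over $S'$ is at least $cy$ by subharmonicity. So at least $cy^4$ of the squares contain a point at distance $c\rho$ from their boundary where $\bar h\ge cy$. By Harnack's inequality, $\bar h\ge cy$ on the middle half of these squares.

Fix one of them. With $\psi$ the Dirichlet free field in $A$, let
\[
 \mathcal W(s)=-\log\Eg_\psi\exp\Big[-\sum_Av(\psi+h-\bar h+s\bar h)\Big]\ge0 .
\]
This function is convex by Pr\'ekopa's theorem. By (F2), $h_z-\bar h_z$ is sub-Gaussian with variance parameter $G_D(z,z)-G_A(z,z)$. Jensen's inequality therefore gives
\[
 \E\mathcal W(0)\le\sum_{z\in A}2\lambda_\epsilon e^{\gamma^2G_D(z,z)/2}\le C\rho^2 .
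\]
Since $h-\bar h$ is harmonic, its supremum norm on the middle half has mean $O(\sqrt{\log y})$. Thus $h\ge cy$ there with probability at least $1/2$. As $e^{cy}\rho^q\to\infty$, (F3) yields $\E\mathcal W(1)\ge c$. By convexity and the Markov property,
\[
 c\le\E\mathcal W'(1)=\sum_A\bar h\,\E v'(\varphi)\le\frac y\pi\sum_A\Delta u .
\]
Summing over the $cy^4$ squares gives $\sum_{S'}\Delta u\ge cy^3$, which contradicts \eqref{e:riesz}.
\end{proof}

\begin{lemma}\label{lem:contr}
There is $c_*>0$ such that the following holds. Let $D$ be the square of side $1$ centered at $x$, let $\eta\le\eta'$, and let $g$ be the harmonic extension of $\eta'-\eta$ to $D$. Then
\[
 \E_D^{\eta'}\varphi_x-\E_D^\eta\varphi_x\le(1-c_*)g(x).
\]
\end{lemma}

\begin{proof}
Fix any boundary condition and let $\mathsf A=G_D-\cov(\varphi)$. By linear interpolation between $\eta$ and $\eta'$, it suffices to show that $(\mathsf Aj)(x)\ge c_*g(x)$, where $j=G_D^{-1}g\ge0$.

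Let $D''\subset D'\subset D$ be concentric, each half the size of the next. Let $\rho$ be the uniform probability on $D''$, and $g_0=G_D\rho$. Harnack's inequality and the maximum principle give $G_D(x,\cdot)\ge cg_0$ and $g\ge cg(x)g_0$. The matrix $G_D^{-1}\mathsf A$ has nonnegative entries. Indeed, if the indicator is approximated by smooth convex potentials included in $v$, then integration by parts identifies these entries with $\cov(v'(\varphi_z),\varphi_{z'})$, and FKG applies. Using this twice, together with the symmetry of $\mathsf A$,
\[
 (\mathsf Aj)(x)\ge c\,(g_0,G_D^{-1}\mathsf Aj)=c\,(g,G_D^{-1}\mathsf A\rho)\ge c\,g(x)(\rho,\mathsf A\rho).
\]
By the Brascamp--Lieb inequality,
\begin{equation}\label{e:cap}
 (\rho,\mathsf A\rho)\ge\E\inf_w\Big[(g_0-w,G_D^{-1}(g_0-w))+\sum_Dv''(\varphi)w^2\Big].
\end{equation}
Suppose that $v''(\varphi)\ge\mathfrak m$, where $\mathfrak m\ge0$ is supported in $D''$, has total mass between $c$ and $C$, and satisfies $(\mathfrak m,G_D\mathfrak m)\le C$. Then $c\le(\mathfrak m,g_0)=(\mathfrak m,g_0-w)+(\mathfrak m,w)$. By Cauchy--Schwarz, the infimum in \eqref{e:cap} is then at least $c$.

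It remains to find such an $\mathfrak m$ with probability at least $1/4$. In $D'$ write $\varphi=h+\psi$, with $h$ the harmonic extension of $\varphi|_{\partial D'}$. Given $h$, the law of $\psi$ has density at most $1/Z(h)$ with respect to the Dirichlet free field, where
\[
 Z(h)=\Eg_\psi\big[e^{-\sum_{D'}v(h+\psi)}1_{|h+\psi|\le K}\big].
\]
By Lemma~\ref{lem:KO}, $|\E h|\le C$. As in the previous proof, (F2) then gives
\[
 \E\sup_{D''}|h|\le C,\qquad \E\,\Eg_\psi\sum_{D'}v(h+\psi)\le C,\qquad \E\,\Pg_\psi(\max|h+\psi|>K)=o(1).
\]
So, with probability at least $1/2$, both $Z(h)\ge c$ and $\sup_{D''}|h|\le C$. For such $h$, the tightness in (F3) passes to the conditional law of $\psi$, and we take $\mathfrak m=c\,\mathfrak n$.
\end{proof}

\subsection{Mixing: Proof of Proposition~\ref{prop:mix}}

By the triangle inequality we may assume that $\eta'=K$ on $B$, so that $\eta\le\eta'$. Let $u=\E_\Lambda^{\eta'}\varphi-\E_\Lambda^\eta\varphi$, regarded as a function on the whole torus. It is nonnegative and subharmonic outside $B$. By Lemma~\ref{lem:KO} and the mean value inequality, $u\le C$ at distance at least $1$ from $B$.

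If $\dist(x,B)\ge5$, then $u(x)\le(1-c)\max_{|z-x|\le4}u(z)$. When the unit square centered at $x$ lies in $\Lambda$, this follows from Lemma~\ref{lem:contr} and a monotone coupling. Otherwise, the random walk from $x$ has probability at least $c$ to hit a block on which $u=0$ before it has moved distance $3$. Iterating,
\begin{equation}\label{e:decay}
 u(x)\le Ce^{-c\dist(x,B)}\qquad\text{if }\dist(x,B)\ge1 .
\end{equation}

Let $n\ge10$. Let $\xi$ be the field on the blocks of $\Lambda$ at distance at least $n$ from $B$, and let $e^{F(\xi)}$ be the density of its law under $\eta'$ with respect to its law under $\eta$. Let $u^\xi$ be the difference of the two conditional means given $\xi$. It satisfies \eqref{e:decay}, since that bound holds for every union of blocks. Differentiation gives $\partial_zF=\Delta u^\xi(z)/2\pi\ge0$, and this vanishes except on the inner boundary of the ring of blocks at distance $n$.

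Let $\phi$ be a Lipschitz cutoff that equals $1$ on this boundary and vanishes at distance $1$ from it. For $g\ge0$ vanishing outside $\Lambda$,
\[
 2\pi(\nabla F,g)\le(\Delta u^\xi,\phi g)\le\|\nabla u^\xi\|_{\ell^2(\operatorname{supp}\phi)}\|\nabla(\phi g)\|_{\ell^2}\le Cn^Ce^{-cn}\|\nabla g\|_{\ell^2}.
\]
The last step uses Caccioppoli's inequality for $u^\xi$, and the Poincar\'e inequality on $B^{n+2}$ for $g$, which vanishes on $B$. By duality, $(\nabla F,G_\Lambda\nabla F)\le Ce^{-cn}$. The entropy bound in (F2) and Pinsker's inequality complete the proof.\qed

\subsection{Absence of zeros: Proof of Proposition~\ref{prop:zero}}

It suffices to prove \eqref{e:zero} on the lattice. With denominators cleared, these inequalities pass to the limit for bounded continuous cylinder functions, and then extend by approximation to bounded measurable functions. The second one, with $H'=0$, gives $\nu_R[e^H]\ne0$.

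Choose $n$ such that the bound in Proposition~\ref{prop:mix} is at most $1/(1000n)$. Set $\delta=1/(100n)$ and $\varepsilon_0=\delta/(100n^2)$. Let $Z_\Lambda(\eta,H)=\E_\Lambda^\eta e^H$. We prove the following by induction on $|\Lambda|$, for all $\eta$ and all $\|H\|\le\varepsilon_0$:
\begin{enumerate}
\item[(a)] $Z_\Lambda\neq0$, and $|\E_\Lambda^\eta[ge^H]|\le e^{|Y\cap\Lambda|}\|g\|_\infty|Z_\Lambda|$ if $g$ is $\cF_Y$-measurable.
\item[(b)] If $\eta,\eta'$ differ on one block $B$, then $Z_\Lambda(\eta',H)/Z_\Lambda(\eta,H)=e^w$ with $|w|\le\delta$.
\end{enumerate}
Both are clear for $\Lambda=\emptyset$. For a block $B\subset\Lambda$ we have $Z_\Lambda=\E_\Lambda^\eta Z_{\Lambda\setminus B}$. By (b) for $\Lambda\setminus B$, this implies $0<\E_\Lambda^\eta|Z_{\Lambda\setminus B}|\le e|Z_\Lambda|$. Choosing $B\subset Y\cap\Lambda$, if there is such a block, gives (a).

Integrating the logarithmic derivative along the segment from $H$ to $H'$, we obtain from (a) that
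\begin{equation}\label{e:segment}
 Z_\Lambda(\eta,H')/Z_\Lambda(\eta,H)=e^w,\qquad|w|\le\sum_Ye^{|Y|}\|H_Y-H_Y'\|_\infty .
\end{equation}
For (b), let $H'$ be obtained from $H$ by deleting all terms that meet $B^{n-1}$. For both boundary conditions, \eqref{e:segment} then holds with $|w|\le4n^2\varepsilon_0$. Moreover $Z_\Lambda(\eta,H')=\E_\Lambda^\eta g$, where $g=Z_{\Lambda\setminus B^n}(\cdot,H')$. By the Markov property, $g$ is the same function for $\eta$ and $\eta'$, and depends only on the at most $8n$ blocks of $\Lambda$ at distance exactly $n$ from $B$. If there are none, $g$ is constant. Otherwise the induction hypothesis gives $g=g_0(1+g_1)$ with $g_0\ne0$ constant and $|g_1|\le9n\delta$. The two expectations of $g_1$ differ by at most $\delta/50$, by Proposition~\ref{prop:mix}. This proves (b). Finally, (a) and \eqref{e:segment} for $\Lambda=\T$ give \eqref{e:zero}.\qed

\subsection{Removing the interaction: Proof of Proposition~\ref{prop:hole}}

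By Fatou's lemma it suffices to work on the lattice, in $D=Y^3$, with an arbitrary boundary condition. For a union of blocks $A\subset Y$, let $\E^A$ be the expectation with $v$ set to $0$ in $A$.

First, $|\E^A\varphi|\le C$ on $Y^1$. If $D=\T$, the mean is zero by symmetry. Otherwise we may take $\eta\equiv K$, so that the mean is nonnegative and subharmonic. By Lemma~\ref{lem:KO} and the mean value inequality, it is bounded at $\ell^\infty$ distance $3/2$ from the set $Y$. The maximum principle gives the claim. Hence (F2) bounds $\E^Ye^{\varphi(g)}$ by $\exp(C\|g\|_{L^1}+\frac12(g,Gg)+o(1))$.

It remains to show that $\E^Ye^{-V(Y)}\ge C^{-|Y|}$. Restore the interaction one block at a time, always choosing a block $B\subset A$ adjacent to a block $B'\not\subset A$. Let $\ell$ be the average of $\varphi$ over $B'$. Conditioning on the complement of $B'$, Lemma~\ref{lem:KO} and (F2) give $\E^A|\ell|\le C$. Also
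\[
 V(B)\le e^{\gamma|\ell|}\sum_{x\in B}v(\varphi_x-\ell).
\]
The sum has expectation at most $C$, because $\varphi_x-\ell$ has bounded mean and is sub-Gaussian with parameter $\log(1/\epsilon)+C$. So $\E^Ae^{-V(B)}\ge c$ at each step.\qed

\section{Complex coupling at short distances}\label{sec:uv}

We use a finite-range decomposition. Fix a radial $\kappa\in C_c^\infty(\{|x|<1/8\})$ with $\int\kappa^2=1$, and set $k_t(x)=e^t\kappa(e^tx)$ for $t>0$. Define $\psi_t$ by
\begin{equation}\label{e:psi}
 \hat\psi_t(p)=1-\frac{|p|^2}{2\pi}\int_t^\infty\hat k_s(p)^2\,ds=\frac1{2\pi}\int_{e^{-t}|p|}^\infty\hat\kappa(s)^2s\,ds .
\end{equation}
Thus $\psi_t$ is smooth and radial, has integral $1$, and is supported in $|x|\le e^{-t}/4$. Set $k_0=c_0\psi_0$, where $c_0>0$ is so small that $c_0^2|p|^2\hat\psi_0\le2\pi$. Let $W$ be white noise on $[0,\infty)\times\T$ with intensity $(\delta_0+dt)\,dy$. Then we can realize $\Pg$ as
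\[
 \varphi=\Phi+kW,\qquad kW(x)=\int k_t(x-y)\,W(dt,dy),
\]
where $\Phi$ is smooth, contains the constant mode, and is independent of $W$. Let $\Cg$ be the covariance of $kW$. In this section $\Phi$ is a fixed smooth function and $\Eg$ averages over $W$.

We let the couplings depend on position. Fix $\gamma_0=2b_0\in(0,2)$. A \emph{parameter} is a small element
\[
 \vartheta=(\gamma-\gamma_0,\lambda^+-\lambda_0,\lambda^--\lambda_0)\in C^2(\T)\times L^\infty(\T)\times L^\infty(\T).
\]
It determines the functions $q=2+\gamma^2/2$ and $a=\gamma/q$, which equal constants $q_0,a_0$ when $\vartheta=0$. For a large integer $L$, put $t_j=j\log L$ and
\[
 \zeta_j(x)=\int_{t\le t_j}k_t(x-y)a(y)\,W(dt,dy),\qquad v_j(x)=\Eg\,\zeta_j(x)^2=a(x)^2t_j+O(1).
\]
The error term is uniform in $j$ and $L$ because $a$ is Lipschitz. For real $\vartheta$ define
\[
 V_\vartheta^\pm=\lim_{j\to\infty}\lambda^\pm e^{\pm q(a\Phi+\zeta_j)-q^2v_j/2}\,dx,\qquad
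 V_\vartheta^\beta=e^{q\beta}V_\vartheta^++e^{-q\beta}V_\vartheta^-,\qquad
 \beta=\sum_k\sigma_k\Cg(\cdot-x_k).
\]
For constant $\gamma$, uniqueness of the GMC \cite{Sha} gives $V_\vartheta^\pm=e^{-c_1\gamma^2}\lambda^\pm M^\pm$, where $c_1$ depends only on the kernels. We choose $\lambda_0$ so that $V_0^0$ is the interaction $V$ at $b_0$.

For a union of blocks $U$, set
\[
 \|\Phi\|_U^2=\sum_{B\subset U}\|\Phi\|_{C^2(B)}^2,\qquad\cN_U=\sum_{B\subset U}\|\nabla\Phi\|^2_{C^1(B)} .
\]

\begin{proposition}\label{prop:uv}
For every $\varepsilon>0$ there are $r,c,C>0$ such that the following holds for all $R$, $U$ and $\Phi$. Let $|\Psi|\le1$ be a function of the noise in $\{(t,y):\dist(y,U^c)\le e^{-t}/4\}$. On the space of parameters that vanish within distance $1$ of $U^c$, the function
\[
 \cZ(\vartheta)=\Eg\big[\Psi\,e^{-V_\vartheta^\beta(U)}\big]
\]
extends holomorphically to the complex ball $\|\vartheta\|<r$, and
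\begin{equation}\label{e:uv}
 |\cZ(\vartheta)|\le C^{|U|}\exp\Big(\varepsilon\cN_U-c\sum_{B\subset U}\inf_B\Phi^2\Big).
\end{equation}
\end{proposition}

\subsection{Polynomial approximations}

We first replace $\beta$ by the smooth function $\beta_n$ obtained by keeping only the scales $t\le t_n$ in $\Cg$. Put $\chi_j=a\Phi+\beta_n+\zeta_j$ and
\begin{equation}\label{e:m}
 m_j^\pm=L^{-2j}\lambda^\pm e^{\pm q\chi_j-q^2v_j/2}=\lambda_j^\pm e^{q(\pm\chi_j-t_j)} .
\end{equation}
The second equality defines $\lambda_j^\pm$. It is holomorphic in $\vartheta$, and its modulus is bounded above and below.

A \emph{$j$-square} is an $L$-adic square $I\subset U$ of side $L^{-j}$. We write $I'\prec I$ for its $L^2$ children and $[\,\cdot\,]_I$ for the average over $I$. Two $j$-squares \emph{touch} if their closures meet. Let $\cG_j$ be generated by the noise with $t\le t_j$. Given $\cG_j$, the fields $\chi_{j'}$ on two sets of $j$-squares that do not touch are independent.

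Since $\gamma_0<2$, we can fix $p\in(1,2]$ and $\varkappa\in(0,1/2]$ with $(p-1)(2-p\gamma_0^2/2)>\varkappa$. For small real $\vartheta$, the ratio $\mathsf w=m_{j+1}^\pm(x)/m_j^\pm(x)$ is independent of $\cG_j$, and
\begin{equation}\label{e:ratio}
 L^2\,\Eg\mathsf w=1,\qquad L^2\,\Eg\mathsf w^p\le L^{-\varkappa}\le1/2 .
\end{equation}

Let $y_0,y_1$ be large constants, let $\delta=e^{-q_0y_0}$, and let $\xi$ be an auxiliary standard Gaussian variable. For a $j$-square $I$ define
\begin{equation}\label{e:uI}
 u_I=\sum_\pm\Big[\lambda_j^\pm e^{-q^2/2}\,\E_\xi\,e^{q\min(\pm(\chi_j+\xi)-t_j,\,-y_0)}\Big]_I,\qquad
 \theta_I=\big[\mathbb P_\xi(|\chi_j+\xi|\le t_j-y_1)\big]_I .
\end{equation}
The thresholds here do not depend on $\vartheta$. The constants will be chosen in the order $L,y_0,y_1$, and $\vartheta$ is then restricted to a ball so small that $|q-q_0|y_0\le1$. Without the minimum, $u_I$ would equal $[m_j^++m_j^-]_I$. For real $\vartheta$ we therefore have
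\begin{equation}\label{e:ubounds}
 c\sum_\pm[m_j^\pm\wedge\delta]_I\le u_I\le C\sum_\pm[m_j^\pm\wedge\delta]_I,\qquad
 0\le\sum_\pm[m_j^\pm]_I-u_I\le C\delta\sum_\pm[(m_j^\pm/\delta)^p]_I,
\end{equation}
with constants independent of $L$ and $\delta$. We take $\delta$ so small that $e_I=1-u_I\in[1/2,1]$.

Fix a cutoff $N$ and two complex numbers $z,\tau$. Put $\tau_I=\theta_I+\tau(1-\theta_I)$. Define $F_I=e_I$ for $N$-squares and, recursively for larger squares,
\begin{equation}\label{e:F}
 F_I=e_I+z\tau_I\Big(\prod_{I'\prec I}F_{I'}-e_I\Big),\qquad\quad
 \cZ_{n,N}(\vartheta,z,\tau)=\Eg\Big[\Psi\prod_{B\subset U}F_B\Big].
\end{equation}
Thus $z$ is a weight for subdividing a square, and $\tau$ is an additional weight for subdividing one in which the field is large. At $z=\tau=1$, $\prod_BF_B$ is the product of the $e_I$ over all $N$-squares. For real $\vartheta$ this tends to $\exp(-V_\vartheta^{\beta_n}(U))$ in probability as $N\to\infty$. Indeed, the sum of $|\log e_I+[m_N^++m_N^-]_I|$ has expectation $O(L^{-\varkappa N})$, by \eqref{e:ratio} and \eqref{e:ubounds}.

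A \emph{forest} is a set $T$ of $j$-squares, $0\le j<N$, that contains the ancestors of its elements. Its \emph{leaves} are the elements with no child in $T$. Let $\partial T$ consist of the squares not in $T$ that are blocks or children of non-leaf elements of $T$. Iterating \eqref{e:F} gives
\begin{equation}\label{e:forest}
 \prod_BF_B=\sum_Tz^{|T|}\prod_{I\in T}\tau_I\prod_{I\text{ leaf}}d_I\prod_{I\in\partial T}e_I,\qquad
 d_I=\prod_{I'\prec I}e_{I'}-e_I .
\end{equation}
There are at most $2^{|U|+L^2k}$ forests with $k$ elements.

The next three lemmas bound $\cZ_{n,N}$ in three regions. In them, $\mathcal M$ stands for a bound of the form $C^{|U|+n}\exp(C\|\Phi\|_U^2)$, uniform in $N$.

\begin{lemma}\label{lem:complex}
The function $\cZ_{n,N}$, a polynomial in $(z,\tau)$, extends holomorphically to a complex ball of parameters of fixed radius. There is $z_0>0$ such that $|\cZ_{n,N}|\le\mathcal M$ on this ball when $|z|\le z_0$ and $|\tau|\le1$.
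\end{lemma}

\begin{lemma}\label{lem:rg}
There is $\tau_0>0$ such that $|\cZ_{n,N}|\le\mathcal M$ for real $\vartheta$, $|z|\le2$ and $|\tau|\le\tau_0/2$.
\end{lemma}

\begin{lemma}\label{lem:damp}
There is $\tau_1>0$ such that $|\cZ_{n,N}|\le1$ for real $\vartheta$, $z=1$ and $|\tau|+|1-\tau|<1+\tau_1$. Moreover, for real $\vartheta$,
\begin{equation}\label{e:quad}
 \Eg\,e^{-V_\vartheta^{\beta_n}(U)}\le C^{|U|}\exp\Big(-c\sum_{B\subset U}\inf_B\Phi^2\Big).
\end{equation}
\end{lemma}

\subsection{Complex parameters: Proof of Lemma~\ref{lem:complex}}

Expand each $d_I$ in \eqref{e:forest} into its two terms. Each resulting monomial has $k\le C(|U|+|T|)$ factors $e_I$ or $\tau_I$, and every square occurs at most twice. By \eqref{e:uI}, the monomial is an average, over one point $\mathsf x_i$ in each of these squares, of
\[
 \E_\xi\prod_{i=1}^kg_i(Y_i),\qquad Y_i=\chi_{j_i}(\mathsf x_i)+\xi_i .
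\]
Here the $\xi_i$ are independent, and the functions $g_i$ on $\R$ are uniformly bounded and holomorphic in $\vartheta$. It suffices to extend $\Eg\E_\xi[\Psi\prod g_i(Y_i)]$ with the bound $C^k\exp(C\|\Phi\|_U^2)$.

Condition on the noise within distance $1/4$ of $U^c$. This fixes $\Psi$, and $a=a_0$ in that region. The vector $Y$ is then Gaussian. Its mean is $\bar Y+(h(\mathsf x_i))_i$, where $\bar Y$ does not depend on $\vartheta$ and $h=(a-a_0)\Phi$. Its covariance has the form $\Sigma=1+\mathsf Ka^2\mathsf K^*$, where $\mathsf K$ is a real operator that does not depend on $\vartheta$. Let $\Sigma_0$ be the covariance at $\vartheta=0$. If $|a^2/a_0^2-1|\le1/4$, then
\[
 \|\Sigma_0^{-1/2}\Sigma\Sigma_0^{-1/2}-1\|\le1/4 ,
\]
also for complex $a$. Hence the Gaussian density of $Y$ on $\R^k$ is holomorphic in $\vartheta$, and its $L^1$ norm is at most $C^k\exp(C|s|^2)$, where $s=\Sigma_0^{-1/2}(h(\mathsf x_i))_i$.

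To bound $|s|$, we produce the vector $(h(\mathsf x_i))$ by shifting the noise and the $\xi_i$. Shift the noise by $h/(a_0c_0)$ at $t=0$ and by $-k_t*\Delta h/(2\pi a_0)$ for $t>0$. This shift vanishes in the conditioned region, and its squared norm is at most $C\|h\|_{H^1}^2$. By \eqref{e:psi}, at $\vartheta=0$ it adds $\psi_{t_j}*h$ to $\chi_j$. The remainder $h-\psi_{t_j}*h$ is at most $CL^{-2j}\|h\|_{C^2(B^1)}$ on a block $B$, and we produce it by shifting the $\xi_i$. A block contains at most $2L^{2j}$ points $\mathsf x_i$ with $j_i=j$. Therefore
\[
 |s|^2\le C\|h\|_{H^1}^2+C\sum_jL^{2j}L^{-4j}\|\Phi\|_U^2\le C\|\Phi\|_U^2 .
\]
The sum over forests now converges for small $z$.\qed

\subsection{Convergence of the forest expansion: Proof of Lemma~\ref{lem:rg}}

The argument is a finite-range polymer recursion in the style of \cite{Bry}. For a $j$-square set
\[
 \Pi_I=\sum_\pm\Big[(m_j^\pm/\delta)^p+(m_j^\pm/\delta)\big(L^j\dist(\cdot,U^c)\big)^{-1/2}\Big]_I ,
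\]
and let $\Pi(X)=\sum_{I\in X}\Pi_I$ for a set $X$ of $j$-squares. Call $I$ \emph{big} if $\Pi_I>1$. By \eqref{e:ratio},
\begin{equation}\label{e:Pi}
 \Eg\Big[\sum_{I'\prec I}\Pi_{I'}\,\Big|\,\cG_j\Big]\le L^{-\varkappa}\Pi_I .
\end{equation}

\emph{Step 1: cancellation at the leaves.} A leaf $I$ is \emph{isolated} if it touches no other $j$-square of $T$. Suppose that $I$ is isolated and does not touch $U^c$. Then the noise with $t\in(t_j,t_{j+1}]$ on which $d_I$ depends enters neither $\Psi$ nor any other factor of its term in \eqref{e:forest}. So $d_I$ may be replaced by $\Eg[d_I|\cG_j]$. Put $\tilde d_I=|\Eg[d_I|\cG_j]|$ for these leaves, and $\tilde d_I=|d_I|$ for all others. Since $0\le e_I\le1$,
\begin{equation}\label{e:major}
 |\cZ_{n,N}|\le\sum_T2^{|T|}\,\Eg\Big[\prod_{I\in T}|\tau_I|\prod_{I\text{ leaf}}\tilde d_I\Big].
\end{equation}
With constants $C_L$ independent of $\delta$, we have
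\begin{equation}\label{e:leaf}
 \tilde d_I\le C_L\delta,\qquad
 \Eg[\tilde d_I^{\,2}|\cG_j]\le C_L\delta^2\Pi_I,\qquad
 \Eg[\tilde d_I|\cG_j]\le C_L\delta\,\Pi_I\ \text{ if $I$ is isolated}.
\end{equation}
The first two bounds follow from $|d_I|\le u_I+\sum u_{I'}$, $u_I^2\le C\delta^2\Pi_I$ and \eqref{e:Pi}. If $I$ touches $U^c$, the third follows from the same bound on $|d_I|$ and the second term of $\Pi_I$. Otherwise, write $d_I=u_I-\sum u_{I'}+O((\sum u_{I'})^2)$, and use \eqref{e:ubounds} together with $\Eg[\sum[m_{j+1}^\pm]_{I'}|\cG_j]=[m_j^\pm]_I$.

\emph{Step 2: the recursion.} For a set $X$ of $j$-squares, with $|X|$ its cardinality, let
\[
 \mathcal K_j(X)=\sum_T4^{|T|}\,\Eg\Big[\tau_0^{\#\{I\in T\text{ big}\}}\prod_{I\text{ leaf}}\tilde d_I\,\Big|\,\cG_j\Big],
\]
where the sum is over forests that start at level $j$ and have root set $X$. This factorizes over the connected components of $X$. The number of connected sets of $m$ squares containing a given square is at most $C_0^m$, with $C_0=22$. Let $A=8C_0^2$. We claim that $L,\varepsilon_1,\delta,\tau_0$ can be chosen so that
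\begin{equation}\label{e:K}
 \mathcal K_j(X)\le\varepsilon_1A^{-|X|}\min(1,\Pi(X))\qquad\text{for connected }X .
\end{equation}

We use downward induction, starting from $\mathcal K_N(X)=0$. We have $\mathcal K_j(X)=\tau_0^{\#\{I\in X\text{ big}\}}\mathcal S$, where
\[
 \mathcal S=4^{|X|}\sum_Y\Eg\Big[\mathcal K_{j+1}(Y)\prod_{I\in X\setminus\bar Y}\tilde d_I\,\Big|\,\cG_j\Big].
\]
Here $Y$ ranges over sets of children of $X$, and $\bar Y$ is its set of parents. If $Y$ is connected, then
\begin{equation}\label{e:geom}
 |\bar Y|\le4+8|Y|/L .
\end{equation}
To see this, traverse $Y$ by a walk of length at most $2|Y|$, and cut the walk into pieces of length $L$, each of which meets at most four parents. Let $k$ be the number of components of $Y$ plus the number of leaves in $X\setminus\bar Y$. There are three types of terms in $\mathcal S$.

If $k=1$ and $Y=\emptyset$, then $X$ is one isolated leaf. This term is at most $4C_L\delta\min(1,\Pi(X))$.

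If $k=1$ and $Y\neq\emptyset$, then $Y$ is connected and $\bar Y=X$. Let $m_0$ be the least possible value of $|Y|$. Then $m_0\ge|X|$, and $m_0\ge2|X|$ if $|X|\ge8$ and $L\ge32$, by \eqref{e:geom}. Use $\min(1,\Pi(Y))\le\sum_{I'\in Y}\min(1,\Pi_{I'})$, and sum first over the $Y$ containing a given $I'$. By \eqref{e:Pi}, these terms contribute at most
\[
 2\varepsilon_14^{|X|}(C_0/A)^{m_0}\min\big(L^2|X|,L^{-\varkappa}\Pi(X)\big)
 \le2(8C_0)^8\varepsilon_1(2A)^{-|X|}\min\big(L^2|X|,L^{-\varkappa}\Pi(X)\big).
\]

Let $k\ge2$, and assume that $\delta$ is small compared with $\varepsilon_1$. By \eqref{e:Pi}, \eqref{e:leaf} and the induction hypothesis, the $i$-th factor is at most $\varepsilon_1A^{-|Y_i|}s_i$, where $0\le s_i\le1$ and $\Eg[s_i^2|\cG_j]\le\Pi(X)$. Here $Y_i$ is the corresponding component, or is empty for a leaf. By Cauchy--Schwarz, $\Eg[\prod s_i|\cG_j]\le\min(1,\Pi(X))$. Also $|X|\le4k+8|Y|/L$. So, if $(16A)^{8/L}\le2$, then $4^{|X|}\le(4A)^{-|X|}(16A)^{4k}2^{|Y|}$. The sum of $(2/A)^{|Y_i|}$ over all choices of one leaf or component is at most $2L^2|X|$. For small $\varepsilon_1$, these terms therefore contribute at most $\min(1,\Pi(X))$ times
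\[
 (4A)^{-|X|}\sum_{k\ge2}\frac{\big(2(16A)^4L^2\varepsilon_1|X|\big)^k}{k!}\le C_L\varepsilon_1^2(2A)^{-|X|}.
\]

Choosing first $L$ large, then $\varepsilon_1$ small, and then $\delta$ small, we obtain
\[
 \mathcal S\le\varepsilon_1(2A)^{-|X|}\min(C_L|X|,\Pi(X)).
\]
If $X$ has no big square, then $\Pi(X)\le|X|\le2^{|X|}$ and \eqref{e:K} follows. Otherwise $\Pi(X)>1$, and \eqref{e:K} follows with $\tau_0=1/C_L$. In particular $\sum_X\mathcal K_0(X)\le2^{|U|}$, the sum being over all sets of blocks in $U$.

\emph{Step 3: most big squares have small $\tau_I$.} A big $j$-square has $\sup_I|\chi_j|\ge t_j-y_0-C$. Hence, for any $K_2$, we can choose $y_1$ such that $\theta_I\le\tau_0/2$ for all big squares on which $\chi_j$ oscillates by at most $K_2$. These squares have $|\tau_I|\le\tau_0$, and all squares have $|\tau_I|\le1$.

Since $|\nabla\beta_n(x)|\le C\sum_k(|x-x_k|+L^{-n})^{-1}$, the oscillation of $\beta_n$ is at most $C$ on all but $Cn$ squares. Let $K_1$ be large. By Lemma~\ref{lem:osc}, outside an event of probability $e^{-cK_1^2|T|}$, the oscillations of $a\Phi+\zeta_j$ over the squares of $T$ sum to at most $K_1|T|+C\|\Phi\|_U^2$. Fix $K_1$ so large that the exceptional events contribute at most $C^{|U|}$ to \eqref{e:major}; here we use $\tilde d_I\le1$. Outside the exceptional event, the number of squares of $T$ on which $\chi_j$ oscillates by more than $K_2$ is at most $2K_1|T|/K_2+C\|\Phi\|_U^2+Cn$. For $K_2$ large, this gives
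\[
 \prod_{I\in T}|\tau_I|\le\mathcal M\,2^{|T|}\tau_0^{\#\{I\in T\text{ big}\}} .
\]
The lemma now follows from \eqref{e:major} and Step~2.\qed

\subsection{Damping of large fields: Proof of Lemma~\ref{lem:damp}}

Let $\phi(s)=s-s^p/p$ for $0\le s\le1$ and $\phi(s)=\phi(1)$ for $s\ge1$. Then $\phi$ is nondecreasing, and $\phi(s)\ge s-s^p/p$ for all $s\ge0$. By \eqref{e:ratio}, $L^2\Eg\phi(s\mathsf w)\ge\phi(s)+\frac14\min(1,s^p)$, first for $s\le1$ and then by monotonicity for all $s$. Put
\[
 S_I=\sum_\pm[\phi(m_j^\pm/\delta)]_I,\qquad\Pi_I^*=\sum_\pm[\min(1,m_j^\pm/\delta)^p]_I .
\]
Given $\cG_j$, the sum $\sum_{I'\prec I}S_{I'}$ has mean at least $S_I+\Pi_I^*/4$ and second moment at most $C_L\Pi_I^*$. Using $e^{-s}\le1-s+s^2/2$ and \eqref{e:ubounds}, we can thus fix $\eta>0$ such that
\begin{equation}\label{e:super}
 \max\Big\{e_I,\ \Eg\big[e^{-9\eta\sum_{I'\prec I}S_{I'}}\big|\cG_j\big]^{1/9}\Big\}\le e^{-\eta S_I-\eta\Pi_I^*/8}.
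\end{equation}
Markov's inequality gives $1-\theta_I\le C\Pi_I^*$. So, for small $\tau_1$,
\begin{equation}\label{e:tau}
 |\tau_I|+|1-\tau_I|\le1+\tau_1(1-\theta_I)\le e^{\eta\Pi_I^*/8}.
\end{equation}

We claim that, for $z=1$ and every set $X$ of $j$-squares,
\begin{equation}\label{e:damp}
 \Eg\Big[\prod_{I\in X}|F_I|\,\Big|\,\cG_j\Big]\le\prod_{I\in X}e^{-\eta S_I}.
\end{equation}
This is clear for $j=N$. For $j<N$, multiply out $F_I=(1-\tau_I)e_I+\tau_I\prod F_{I'}$ and apply the bound at level $j+1$. Color the $j$-squares with nine colors so that touching squares have different colors. H\"older's inequality over the colors, independence within each color, \eqref{e:super} and \eqref{e:tau} then give \eqref{e:damp}. The case $j=0$ is the first assertion of the lemma.

For \eqref{e:quad}, the same coloring reduces us to one block $B$. We may assume that $y=\inf_B|\Phi|$ is large. Choose $j$ with $L^j\le y<L^{j+1}$. The norm $\|\beta_n+\zeta_j\|_{L^2(B)}$ has mean $O(\sqrt{\log y})$ and is a $C$-Lipschitz function of the noise. Hence, outside an event of probability $Ce^{-cy^2}$, we have $|\chi_j|\ge cy$ on half of $B$. Then the sum of the $S_I$ over the $j$-squares of $B$ is at least $cL^{2j}\ge cy^2$. Now use \eqref{e:damp} with $\tau=1$ and $N\to\infty$.\qed

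\subsection{Analytic continuation: Proof of Proposition~\ref{prop:uv}}

We apply Lemma~\ref{lem:two} four times, each time shrinking the ball of parameters by a fixed factor.

First, Lemmas~\ref{lem:complex} and~\ref{lem:rg} and Lemma~\ref{lem:two}(ii), in the variable $z$, give $|\cZ_{n,N}(\vartheta,1,\tau)|\le\mathcal M$ for complex $\vartheta$ and $|\tau|\le\tau_0/2$.

Second, this bound, Lemma~\ref{lem:damp} and Lemma~\ref{lem:two}(ii), in the variable $\tau$, give $|\cZ_{n,N}(\vartheta,1,1)|\le\mathcal M$. By Vitali's theorem, the limit $\cZ_n(\vartheta)=\Eg[\Psi\exp(-V_\vartheta^{\beta_n}(U))]$ extends holomorphically with the same bound.

Third, we let $n\to\infty$. Let $A_n$ be the part of $U$ within distance $L^{-n}$ of the points $x_k$, and let $\sigma=\max|\sigma_k|<1$. Then $\beta_n=\beta$ on $U\setminus A_n$, and $|\beta_n|\le\sigma t_n+C$. For real $\vartheta$ and $s\in(0,1)$, Jensen's inequality conditionally on $\cG_n$ gives
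\[
 \Eg\big[V_\vartheta^0(A_n)^s\big]\le C\,\Eg\sup_{A_n}e^{sq(|a\Phi+\zeta_n|-t_n)}\le Ce^{C\|\Phi\|_U}L^{-n(s\min q-Cs^2)} .
\]
Take $\vartheta$ so small that $\min q-\sigma\max q\ge c$, and then take $s$ small. Since $|e^{-x}-e^{-x'}|\le|x-x'|^s$, we find that $\cZ_n\to\cZ$ and $|\cZ_{n+1}-\cZ_n|\le Ce^{C\|\Phi\|_U}e^{-cn}$ at real points. By Lemma~\ref{lem:two}(i), these differences are summable on a complex ball. So $\cZ$ extends, with $|\cZ|\le C^{|U|}\exp(C\|\Phi\|_U^2)$.

Finally, Lemma~\ref{lem:two}(i) interpolates between this bound and \eqref{e:quad}. For any $\omega\in(0,1/2)$, on a ball depending on $\omega$,
\[
 |\cZ|\le C^{|U|}\exp\Big(C\omega\|\Phi\|_U^2-\frac c2\sum_B\inf_B\Phi^2\Big).
\]
As $\|\Phi\|_U^2\le C\cN_U+C\sum_B\inf_B\Phi^2$, a small $\omega$ gives \eqref{e:uv}.\qed

\section{Proof of main results}\label{sec:main}

\subsection{Infinite-volume limit}\label{sec:limit}

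Change the boundary condition of a square of side $2n$ one block at a time. By Proposition~\ref{prop:mix}, the law of the field in a fixed bounded set changes by at most $Cne^{-cn}$ in total variation. This compares the lattice measures on any two large tori, and the comparison survives the limit $\epsilon\to0$. Hence $\nu_R$ converges locally in total variation.

By Lemma~\ref{lem:KO} and (F2), the variables $\varphi(1_B)$ have uniformly bounded exponential moments. Truncating them and using Proposition~\ref{prop:mix},
\begin{equation}\label{e:cluster}
 0\le\avg{\varphi(1_B)\varphi(1_{B'})}\le Ce^{-c\dist(B,B')},
\end{equation}
locally uniformly in $b$, and likewise in finite volume and on the lattice.

By Proposition~\ref{prop:hole}, $V(B)$ is uniformly integrable, so $\nu_R[V(B)]\to\avg{V(B)}$. Scaling gives $-\log Z_R=g(\lambda R^q)$, where $g(\lambda)$ is minus the logarithm of the partition function on the unit torus. The function $g$ is concave, and $\lambda R^qg'(\lambda R^q)=R^2\nu_R[V(B)]$. By monotonicity of $g'$, the resulting asymptotics extends from integer to real $R$. Integrating it shows that the free energy exists and that
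\begin{equation}\label{e:f}
 f(b)=(1+b^2)\avg{V(B)} .
\end{equation}

\subsection{Analyticity of the correlation functions}

Fix $b_0$. In this subsection $\nu$ and $V$ are the measure on $\T$ and the interaction at $b_0$, and $\nu$ is extended to the pair $(\Phi,W)$. For real $(b,J)$, Girsanov's formula for $W$ gives
\begin{equation}\label{e:girsanov}
 Z_R(b)\avg O_R=\Gamma_O\int\exp\Big(\Phi(J_0)+Q\sum_k\sigma_k\Phi(x_k)-V_\vartheta^\beta(\T)\Big)\,d\Pg .
\end{equation}
Here $\vartheta=\vartheta(b,J)$ is given by $\gamma\equiv2b$ and $\lambda^\pm=e^{c_1\gamma^2}(\lambda-J_\pm)e^{\pm\gamma\Cg J_0}$, and
\[
 \log\Gamma_O=\tfrac12(J_0,\Cg J_0)+Q(\beta,J_0)+Q^2\sum_{k<k'}\sigma_k\sigma_{k'}\Cg(x_k-x_{k'})+c_1Q^2\sum_k\sigma_k^2 .
\]
Both $\vartheta$ and $\Gamma_O$ are holomorphic in $(b,J)$, and $\vartheta(b_0,0)=0$.

\paragraph{Locality.} For a smooth test function $h$ on the noise space, let $kh=\int k_t*h_t$ and
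\[
 W'(h)=W(h)+\varphi(\Delta kh)/2\pi .
\]
Computing covariances shows that $W'$ is independent of $\varphi$ and has covariance $(h,h')-(\nabla kh,\nabla kh')/2\pi$. Thus its restrictions to sets more than $1/2$ apart are independent. Both properties persist under $\nu$, whose density depends only on $\varphi$. Moreover $W$ and $\Phi$ are finite-range functions of $(\varphi,W')$. Explicitly,
\[
 \Phi=\tilde\psi*\varphi+\Phi',\qquad\tilde\psi=\psi_0+\Delta(k_0*k_0)/2\pi,
\]
where $\Phi'=-kW'$ has the smooth finite-range covariance $\Cg*\tilde\psi$.

\begin{lemma}\label{lem:N}
There is $\varepsilon>0$ such that $\nu[e^{V(U^1)+2\varepsilon\cN_U}|\cF_{\T\setminus U^4}]\le C^{|U|}$ whenever $U^1\neq\T$.
\end{lemma}

\begin{proof}
By the Sobolev inequality, $\cN_U\le C\|\mathcal D\Phi\|^2_{L^2(U)}$, where $\mathcal D$ collects the derivatives of orders $1$ to $4$. With an auxiliary white noise $\xi$ on $U$, write
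\[
 e^{s^2\|\mathcal D\Phi\|^2/2}=\E_\xi\,e^{s(\mathcal D\Phi,\xi)},\qquad(\mathcal D\Phi,\xi)=\varphi(g)+(\mathcal D\Phi',\xi).
\]
The function $g=\tilde\psi*\mathcal D^*\xi$ is smooth, has mean zero, and is supported in $U^1$. Integrate over $\Phi'$, apply Proposition~\ref{prop:hole}, and use $s\|g\|_{L^1}\le|U^1|+s^2\|g\|_{L^2}^2$. The result is at most $C^{|U|}\E_\xi e^{s^2(\xi,\mathsf B\xi)}$, where $\mathsf B\ge0$ has norm at most $C$ and trace at most $C|U|$. For the term $(g,Gg)$ these bounds hold because each component of $\mathcal D$ contains a derivative. Now take $s$ small.
\end{proof}

\paragraph{Bounded activities.} Let $(h_B)$ be a smooth periodic partition of unity, with $h_B$ supported within distance $1/2$ of $B$. For numbers $\mathbf w=(w_B)$, put $w=\sum_Bw_Bh_B$. Let $X_0$ be a connected union of blocks containing all points within distance $2$ of the $x_k$ and of the support of $J$. Define
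\begin{align*}
 \Xi(\mathbf w)&=\exp\big(V(\T)-V^0_{w\vartheta(b,0)}(\T)\big),\\
 \Xi^O(\mathbf w)&=\exp\Big(\Phi(J_0)+Q\sum_k\sigma_k\Phi(x_k)+V(\T)-V^\beta_{w\vartheta(b,J)}(\T)\Big),
\end{align*}
where in the second line we always take $w_B=1$ on $X_0$. By \eqref{e:girsanov},
\begin{equation}\label{e:ratioO}
 \avg O_R=\Gamma_O\,\nu[\Xi^O(\mathbf1)]\big/\nu[\Xi(\mathbf1)] .
\end{equation}
If $\mathbf w$ is supported in $X$, the two interactions in each exponent agree outside $X^1$. Hence $\Xi$ and $\Xi^O$ depend only on $(\varphi,W')$ in $X^3$.

\begin{lemma}\label{lem:act}
There is $C$ such that the following holds for every $\rho\ge1$, with some $r=r(\rho)>0$. For $\mathbf w$ supported in $X$, the conditional expectations of $\Xi(\mathbf w)$ and $\Xi^O(\mathbf w)$ given $\cF_{\T\setminus X^6}$ extend to holomorphic $L^\infty(\cF_{X^7},\nu)$-valued functions on
\[
 |b-b_0|<r,\qquad\|J\|_\infty<r,\qquad|w_B|<\rho+1,
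\]
with norm at most $C^{|X|}$.
\end{lemma}

\begin{proof}
We treat $\Xi^O$; the case of $\Xi$ is the same with no insertions. Let $U=X^2$. Let $\mathcal H$ be generated by $\Phi$ and the noise at distance at least $1/2$ from $U$. The field outside $U^1$ is $\mathcal H$-measurable. Integrating first over the remaining noise under $\Pg$, we find that the conditional expectation equals
\begin{equation}\label{e:act}
 \nu\Big[e^{V(U^1)}\,e^{\Phi(J_0)+Q\sum\sigma_k\Phi(x_k)}\,\cZ(w\vartheta(b,J))\,\Big|\,\cF_{\T\setminus U^4}\Big].
\end{equation}
Here $\cZ$ is the function of Proposition~\ref{prop:uv} with $\Psi=e^{-V(U^1\setminus U)}$, in which the $\mathcal H$-measurable noise is frozen. Apply that proposition with the $\varepsilon$ of Lemma~\ref{lem:N}, choosing $r(\rho)$ so that $w\vartheta(b,J)$ lies in its ball. The terms linear in $\Phi$ are absorbed by the quadratic ones. So the integrand in \eqref{e:act} is bounded by
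\[
 C^{|U|}\exp\Big(V(U^1)+2\varepsilon\cN_U-c\sum_{B\subset U}\inf_B\Phi^2\Big).
\]
If $U^1\ne\T$, Lemma~\ref{lem:N} gives the required bound. If $U^1=\T$, then $e^{V(U^1)}\nu=\Pg/Z_R$. In that case the last term makes the constant mode integrable, the remaining Gaussian integral is at most $C^{|U|}$ for small $\varepsilon$, and $Z_R\ge C^{-R^2}$ by Section~\ref{sec:limit}.

Thus \eqref{e:act} is bounded and holomorphic. At real points it is $\cF_{X^7}$-measurable by the Markov property, and hence it is so at all points.
\end{proof}

\paragraph{Polymer expansion.} Call two blocks adjacent if their distance is at most $20$, and call a connected set of blocks a \emph{polymer}. Let $\nabla_S$ be the product, over $B\in S$, of the differences between the values $w_B=1$ and $w_B=0$, with all other free variables set to $0$. Then $\Xi(\mathbf1)=\sum_S\nabla_S\Xi$, and $\nabla_S\Xi$ factorizes over the components of $S$. Put
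\[
 \mathsf z(X)=\nu[\nabla_X\Xi\,|\,\cF_{\T\setminus X^6}],\qquad
 \mathsf z^O(X)=\nu[\nabla_{X\setminus X_0}\Xi^O\,|\,\cF_{\T\setminus X^6}]\quad(X\supset X_0).
\]
Average over $W'$, which preserves the factorization. Then condition successively on the complements of the sets $X^6$, which are separated for different components. This gives
\begin{equation}\label{e:gas}
 \nu[\Xi(\mathbf1)]=\nu\Big[\sum_{\{X_i\}}\prod_i\mathsf z(X_i)\Big],\qquad
 \nu[\Xi^O(\mathbf1)]=\sum_{X\supset X_0}\nu\Big[\mathsf z^O(X)\sum_{\{X_i\}\not\sim X}\prod_i\mathsf z(X_i)\Big].
\end{equation}
The inner sums are over families of mutually nonadjacent polymers, which in the second formula are also not adjacent to the polymer $X$. By Lemma~\ref{lem:act} and Cauchy's estimate, for complex $(b,J)$,
\[
 \|\mathsf z(X)\|_\infty\le(C/\rho)^{|X|},\qquad\|\mathsf z^O(X)\|_\infty\le C^{|X|}\rho^{-|X\setminus X_0|}.
\]

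For large $\rho$, apply the cluster expansion \cite{KP} at each fixed $\varphi$, and group the clusters according to $Y=\bigcup X_i^7$. This writes the two inner sums in \eqref{e:gas} as $e^H$ and $e^{H^X}$. The interactions $H$ and $H^X$ are holomorphic in $b$, have norm at most $\varepsilon_0$, and differ only in terms that meet $X^{20}$. By Proposition~\ref{prop:zero}, $\nu[e^H]\ne0$ and
\[
 \big|\nu[\mathsf z^O(X)e^{H^X}]\big/\nu[e^H]\big|\le C^{|X|}\rho^{-|X\setminus X_0|}.
\]
There are at most $C^{|X_0|+k}$ polymers $X\supset X_0$ with $|X\setminus X_0|=k$. Fixing $\rho$ large, we conclude that \eqref{e:ratioO} extends holomorphically to $|b-b_0|<r$, $\|J\|_\infty<r$, with
\begin{equation}\label{e:final}
 |\avg O_R|\le C^{|X_0|} .
\end{equation}
The constants $r$ and $C$ do not depend on $R$ or $X_0$.

It remains to let $R\to\infty$. At $b=b_0$, the parameter $\vartheta(b_0,J)$ is supported near the support of $J$. So for small real $J$, $\avg O_R$ is the $\nu_R$-expectation of a bounded local function, by Lemma~\ref{lem:act} with $X=X_0$. By the Markov property this function does not depend on $R$, and $\avg O_R$ converges by Section~\ref{sec:limit}. The same argument applies at every real $b$. Vitali's theorem and \eqref{e:final}, applied first in $J$ and then in $b$, prove Theorem~\ref{thm:main}(ii). By \eqref{e:f}, the free energy is real analytic.

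\subsection{Analyticity of the mass}

Let $s_b(n)$ be the sum in \eqref{e:fm}. We first show that its leading exponential is isolated. The use of the gradient of an eigenfunction follows ideas of Helffer and Sj\"ostrand \cite{HS} and of Klartag \cite{Kla}.

\begin{lemma}\label{lem:pole}
For $b\in(0,1)$ there is a measure $\varrho_b$ with $\int E\,d\varrho_b\le\pi$ such that
\begin{equation}\label{e:spec}
 s_b(n)=\int\Big(\frac{2\sinh(E/2)}E\Big)^2e^{-nE}\,\varrho_b(dE),\qquad n\ge1 .
\end{equation}
It has an atom at some $m\ge c_*$, of weight at least $\pi c_*/m^2$, and no other mass in $[0,m+c_*)$. Moreover $m\le\pi/\avg{\varphi(1_B)^2}$. In particular $\mph(b)=m$.
\end{lemma}

\begin{proof}
Consider \eqref{e:lattice} on an infinite cylinder of circumference $R$, obtained as a limit of long tori. Its rows $\eta\in[-K,K]^{R/\epsilon}$ form a reversible Markov chain. Let $e^{-\mathcal U}d\eta$ be the invariant probability and $\mathsf T=e^{-\epsilon\mathsf H}$ the transition operator, which is positive definite. Let $\mathsf L$ be the operator with Neumann boundary conditions and Dirichlet form
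\[
 \cE(g)=\frac\pi\epsilon\,\E|\nabla g|^2 .
\]

\emph{Step 1: $\mathsf L$ approximates $\mathsf H$.} By Pr\'ekopa's theorem, the transition probability is $e^{-|\eta'-\eta|^2/4\pi}$ times a log-concave function of $\eta'$, up to normalization. So (F2) bounds its covariance by $2\pi$. Also $2\pi\nabla\mathsf Tg=\cov(\eta',g\,|\,\eta)$. Therefore
\[
 2\pi|\nabla\mathsf Tg|^2\le\var(g\,|\,\eta)\le2\pi\,\mathsf T|\nabla g|^2 .
\]
Averaging gives $(1-\mathsf T^2)/2\epsilon\le\mathsf L\le(\mathsf T^{-2}-1)/2\epsilon$. The operator $\mathsf H$ lies between the same two operators, and their resolvents differ by at most $2\epsilon$. Hence
\begin{equation}\label{e:res}
 \|(\mathsf L+1)^{-1}-(\mathsf H+1)^{-1}\|\le2\epsilon .
\end{equation}

\emph{Step 2: $\mathcal U$ is uniformly convex.} Let $u$ be the derivative of the conditional mean of the field, given one row, under a constant shift of that row. Then $u\le1$ and $u$ is subharmonic off the row. By Lemma~\ref{lem:contr}, $u\le1-c_*$ at distance $1$ from the row. Thus $u\le1-c_*\epsilon$ on the two neighboring rows. Now $\partial_x\mathcal U$ is the derivative of the energy within the row plus $\frac1{2\pi}\sum_{x'}(\eta_x-\E[\varphi_{x'}|\eta])$, where $x'$ runs over the two neighbors of $x$ off the row. So the Hessian of $\mathcal U$ has nonpositive off-diagonal entries, by (F1), and row sums at least $c_*\epsilon/\pi$. It is therefore at least $c_*\epsilon/\pi$ as a quadratic form.

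\emph{Step 3: the low spectrum of $\mathsf L$.} Let $m$ be the spectral gap of $\mathsf L$. By Step~2, $m\ge c_*$. Apply Bochner's inequality on the convex cube, and then the Poincar\'e inequality to each $\partial_xg$. For any finite combination $g$ of eigenfunctions, this gives
\begin{equation}\label{e:bochner}
 \|\mathsf Lg\|^2\ge\frac\pi\epsilon\sum_x\cE(\partial_xg)+c_*\cE(g)\ge(m+c_*)\cE(g)-\frac{m\pi}\epsilon|\E\nabla g|^2 .
\end{equation}
So an eigenfunction with eigenvalue $m$ has $\E\nabla g\ne0$, and hence is not orthogonal to all the $\eta_x$. Let $\mathsf P_m$ be the projection onto this eigenspace. The signs of the Hessian imply that $e^{-t\mathsf L}$ preserves increasing functions. By FKG,
\[
 \E[\eta_x\mathsf P_m\eta_y]=\lim_{t\to\infty}e^{mt}\,\E[\eta_xe^{-t\mathsf L}\eta_y]\ge0,
\]
and not all of these numbers vanish. Thus $\mathsf P_m\ell\neq0$ for $\ell=R^{-1/2}\epsilon\sum_x\eta_x$.

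We have $\cE(\ell)=\pi$. If $g$ is invariant under translations of the row, then $\E\nabla g$ is a constant vector, and $\frac\pi\epsilon|\E\nabla g|^2=\cE(\ell,g)^2/\pi$. The last term in \eqref{e:bochner} thus has rank one on invariant functions. It follows that there is at most one invariant eigenfunction with eigenvalue in $(0,m+c_*)$, and it is $g=\mathsf P_m\ell/\|\mathsf P_m\ell\|$. For this $g$, \eqref{e:bochner} gives $\|\mathsf P_m\ell\|^2\ge\pi c_*/m^2$. So the spectral measure of $\ell$ for $\mathsf L$ has first moment $\pi$, and it has the stated atom and gap. Also $\pi/m\ge\var\ell\ge\var\varphi(1_B)$, by averaging over rows and positivity of the covariances.

\emph{Step 4: the limit.} Let $\epsilon\to0$ and then $R\to\infty$, along subsequences. The properties in Step~3 pass to a limit $\varrho_b$. By \eqref{e:res}, $\varrho_b$ is also the vague limit of the spectral measures of $\ell$ for $\mathsf H$. The covariance of the averages of $\ell$ over the time intervals $[0,1)$ and $[n,n+1)$ therefore tends to the right-hand side of \eqref{e:spec}. By Section~\ref{sec:limit}, it also tends to $s_b(n)$.
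\end{proof}

This completes the proof of Theorem~\ref{thm:main}(i).

\begin{proof}[Proof of analyticity of $\mph$]
Fix $b_0$. Apply \eqref{e:final} with $X_0$ a thickened path joining $B$ to $B'$. It shows that $\avg{\varphi(1_B)\varphi(1_{B'})}$ is holomorphic on a fixed disc about $b_0$ and bounded there by $C^{1+\dist(B,B')}$. By \eqref{e:cluster} and Lemma~\ref{lem:two}(i), it decays exponentially on a smaller disc. Hence
\[
 \mathcal S(b,z)=\sum_{n\ge1}s_b(n)z^n
\]
is holomorphic and bounded for $b$ in that disc and $|z|<1$.

The numbers $s_b(n)$ determine $\varrho_b$ and are continuous in $b$. As the bounds in Lemma~\ref{lem:pole} are locally uniform, $\mph$ is continuous. Put $z_*=e^{\mph(b_0)}$, and let $\mathcal C$ be a small circle about $z_*$. For real $b$ near $b_0$, \eqref{e:spec} continues $\mathcal S(b,\cdot)$ to the disc $|z|<z_*e^{c_*/2}$, with a single simple pole at $e^{\mph(b)}$. Away from this pole the continuation is uniformly bounded.

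Cover $\mathcal C$ by two simply connected subdomains of this disc that contain $0$ and stay away from $z_*$. By Lemma~\ref{lem:two}(ii), $\mathcal S(\cdot,z)$ extends holomorphically to a disc about $b_0$, uniformly for $z\in\mathcal C$. For real $b$,
\[
 e^{\mph(b)}=\oint_{\mathcal C}z\,\mathcal S(b,z)\,dz\Big/\oint_{\mathcal C}\mathcal S(b,z)\,dz .
\]
The denominator does not vanish at $b_0$, so the right-hand side is analytic there. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Two auxiliary estimates}

The first lemma consists of the two-constants theorem and a special case of the cross theorem of Bernstein and Siciak \cite{Sic}. Let $\mathbb B_r$ be the ball of radius $r$ in a complex Banach space of functions in which complex conjugation is an isometry.

\begin{lemma}\label{lem:two}
(i) Let $g$ be holomorphic on $\mathbb B_r$, with $|g|\le M_1$ everywhere and $|g|\le M_0\le M_1$ at real points. Then $|g|\le M_0^{1-\omega}M_1^\omega$ on $\mathbb B_{\omega r/4}$ for every $\omega\in(0,1)$.

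\smallskip\noindent
(ii) Let $\Omega\ni0$ be a bounded simply connected domain and $\mathcal K\subset\Omega$ compact. Let $g(\vartheta,z)$ be holomorphic on $\mathbb B_r\times\{|z|<z_0\}$. Suppose that $g(\vartheta,\cdot)$ extends holomorphically to $\Omega$ for real $\vartheta$, and that $|g|\le M$ on both sets. Then, for $z\in\mathcal K$, the function $g(\cdot,z)$ extends holomorphically to $\mathbb B_{cr}$ and is bounded there by $CM$. The constants depend only on $\Omega,\mathcal K,z_0$.
\end{lemma}

\begin{proof}
(i) Write $\vartheta=\vartheta_1+i\vartheta_2$ and consider $s\mapsto g(\vartheta_1+2s\vartheta_2/\omega)$ on the upper half of the unit disc. Seen from $s=i\omega/2$, the semicircle has harmonic measure $\frac4\pi\arctan(\omega/2)\le\omega$. Now use the subharmonicity of $\log|g|$.

(ii) Let $\phi$ map the unit disc conformally onto $\Omega$, with $\phi(0)=0$. Expand $g(\vartheta,\phi(s))=\sum_ng_n(\vartheta)s^n$. By Cauchy's estimate, $|g_n|\le M$ at real points and $|g_n|\le MC^n$ on $\mathbb B_r$. By (i), $|g_n|\le MC^{\omega n}$ on $\mathbb B_{\omega r/4}$. For small $\omega$ the series converges on $\phi^{-1}(\mathcal K)$.
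\end{proof}

The second lemma uses the notation of Section~\ref{sec:uv}, with $\vartheta$ real. For a $j$-square $I$ write $j_I=j$ and $\ell_I=L^{-j}$.

\begin{lemma}\label{lem:osc}
For every forest $T$ and all large $K_1$,
\[
 \Pg\Big(\sum_{I\in T}\operatorname{osc}_I(a\Phi+\zeta_{j_I})>K_1|T|+C\|\Phi\|_U^2\Big)\le e^{-cK_1^2|T|}.
\]
\end{lemma}

\begin{proof}
Let $g=\sum_{I\in T}\ell_I^{-1}1_I$. At each point this is a sum of distinct powers of $L$. So $g^2\le4\sum_I\ell_I^{-2}1_I$ and $\|g\|_{L^2}^2\le4|T|$. By Cauchy--Schwarz, the oscillations of $a\Phi$ sum to at most $C|T|^{1/2}\|\Phi\|_U$.

The sum $\sum_I\ell_I\sup_I|\nabla\zeta_{j_I}|$ has mean at most $C|T|$. It is the supremum of the Gaussian variables $\sum_I\ell_I\,\mathbf e_I\cdot\nabla\zeta_{j_I}(x_I)$ over points $x_I\in I$ and unit vectors $\mathbf e_I$. By Gaussian concentration, it suffices to bound their variances by $C|T|$.

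Let $T_j$ be the set of $j$-squares in $T$, and let $\mathbf f_j=\sum_{I\in T_j}\ell_I\mathbf e_I\delta_{x_I}$. The variance is at most
\[
 C\int\Big\|\sum_j1_{t\le t_j}\nabla k_t*\mathbf f_j\Big\|_{L^2}^2\,(\delta_0+dt).
\]
Define $\tilde{\mathbf f}_j$ by replacing $\delta_{x_I}$ with a rescaled smooth bump of integral one in $I$. Then
\[
 \big\|\nabla k_t*(1_{t\le t_j}\mathbf f_j-\tilde{\mathbf f}_j)\big\|_{L^2}\le Ce^{-|t-t_j|}|T_j|^{1/2}.
\]
For $t\le t_j$, this holds because each square contributes a function of norm at most $C(e^tL^{-j})^2$, and at most $C(e^tL^{-j})^{-2}$ of these overlap. For $t>t_j$, it follows from $\|k_t\|_{L^1}\le Ce^{-t}$ and $\|\nabla\tilde{\mathbf f}_j\|_{L^2}\le CL^j|T_j|^{1/2}$. By Cauchy--Schwarz in $j$, these errors contribute at most $C|T|$. By \eqref{e:psi}, the main term is at most $C\|\sum_j\tilde{\mathbf f}_j\|_{L^2}^2\le C\|g\|_{L^2}^2\le C|T|$.
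\end{proof}

\section{Discussion of the conjectures and open questions}\label{app:q}

The divergence of perturbation theory at $b^2=1/2$, discussed in \cite[Appendix~B]{ABHZ}, concerns the expansion in $\mu$ about $\mu=0$. Theorem~\ref{thm:main} shows that it produces no singularity in $b$ at positive $\mu$. The same holds at the points $b^2=1/n$, where the $n$-th moment of the GMC becomes infinite.

By Corollary~\ref{cor}, it would be enough to prove \eqref{e:conj1}--\eqref{e:conj2} for $b$ in an arbitrarily small interval. Our argument does not use integrability and gives no such proof. It also gives no useful lower bound on the radius of analyticity near either end of $(0,1)$. In particular, it does not address the continuation to the sine-Gordon model asked for in the second half of \cite[Question~1]{ABHZ}.

\begin{question}
Is the expansion in $b^2$ about the massive free field Borel summable? By Theorem~\ref{thm:main}, the Feynman diagrams would then determine the correlation functions for all $b<1$.
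\end{question}

\begin{question}
In units of $\mph$, do the correlation functions of $\varphi$ continue analytically through $b=1$, and is the continuation invariant under $b\mapsto1/b$?
\end{question}

\end{document}
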